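\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqdef}{\stackrel{\textrm{\tiny def}}{=}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\opp}{\mathsf{OPP}}
\newcommand{\ear}{\mathsf{EAR}}
\newcommand{\tri}{\textsc{Tri}}

\title{The Exact Revenue Gap of Multi-Unit Posted Pricing\\ and the Tight $k$-Unit Prophet Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller with $k$ identical items meets unit-demand buyers one at a time, in an order she does not control. Their values are independent, with known distributions. For every $k$, we determine the exact worst-case ratio between her best posted-price revenue and the revenue of Myerson's auction. Equivalently, we determine the tight constant in the $k$-unit prophet inequality. It is
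\[
\gamma_k ~=~ \min_{\tau}~\frac{1+\E[\min\{N_\tau,\,k-1\}]}{1+\E[\min\{N'_\tau,\,k\}]},
\]
where $N$ and $N'$ are independent unit-rate Poisson processes and $\tau\in[0,\infty]$ ranges over the stopping times of $N$. This gives the classical $\gamma_1=1/2$, followed by $\gamma_2\approx0.6269$, $\gamma_3\approx0.6852$ and $\gamma_4\approx0.7216$.

For $k\ge2$, the best previous guarantee was the tight ratio against the ex-ante relaxation, due to Jiang, Ma and Zhang. The constant $\gamma_k$ is strictly larger for every $k\geq2$.
\end{abstract}

\section{Introduction}

How much does a seller lose by posting prices instead of running an optimal auction? This is a basic question in the study of simple mechanisms, and its answer depends on the supply.

Take an airline with $k$ seats on a flight. To run Myerson's auction \cite{M81}, it would have to collect all bids before confirming any seat. An actual sale is different in three ways:
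\begin{itemize}
\item Customers arrive in an order that the airline cannot choose.
\item Each customer sees one fare and decides at once.
\item The fare may change as seats are sold, but a sale is final.
\end{itemize}
For one seat, these restrictions cost exactly a factor of $2$ in the worst case. In this work we find the exact factor for every number of seats.

\subsection{Background}

Let $\mathbf F=\{F_j\}_{j\in[n]}$ be the independent value distributions of the buyers. Three objects are relevant (see Section~\ref{sec:mech} for details).
\begin{itemize}
\item {\sf Online Posted Pricing} ($\opp$): The buyers arrive in a fixed order. Each receives a take-it-or-leave-it price, which may depend on his identity and on the sales so far.
\item {\sf Myerson Auction} ($\opt$): The revenue-optimal auction, which sees all bids at once.
\item {\sf Ex-Ante Relaxation} ($\ear$): An upper bound on $\opt$, obtained by enforcing the supply constraint only in expectation.
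\end{itemize}
Following Jin, Jiang, Lu and Zhang \cite{JJLZ21}, we measure the loss by the \emph{revenue gap}
\[
\Re_{\opt/\opp}(k)~\eqdef~\sup\frac{\opt(\mathbf F)}{\opp(\mathbf F)},
\]
where the supremum is over all $n$, all distributions and all orders. The gap $\Re_{\ear/\opp}(k)$ is defined in the same way.

The same question arises in optimal stopping \cite{HKS07,CHMS10,CFPV19}. A gambler observes independent nonnegative values in sequence and may keep $k$ of them, while a prophet keeps the $k$ largest. For $k=1$ the gambler can secure half of the prophet's expected reward, and in general no more \cite{KS78}.

\vspace{.1in}
\noindent{\bf From the Relaxation to the True Benchmark.}
Hajiaghayi, Kleinberg and Sandholm \cite{HKS07} began the study of the $k$-unit problem in 2007. Alaei \cite{A14} proved the guarantee $1-1/\sqrt{k+3}$, whose loss has the correct order. Jiang, Ma and Zhang \cite{JMZ22} then found the optimal guarantee against the ex-ante relaxation for every $k$. They also gave a two-unit instance on which the gambler gets only about $0.6269$ of the prophet's reward, whereas their guarantee is about $0.6148$. To our knowledge, the tight ratio against the prophet has remained open for every $k\ge2$.

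The two benchmarks behave differently. Splitting a buyer into many small buyers hurts the gambler and leaves the relaxation unchanged, so the worst case for the relaxation is a Poisson limit. The same operation also hurts the prophet, so its effect on the true ratio is unclear.

\subsection{An overview of our results}

Let $(N_t)_{t\ge0}$ be a unit-rate Poisson process, with $N_\infty=\infty$. Define
\begin{equation}\label{eq:gamma}
Q(t)~\eqdef~\E[\min\{N_t,k\}],
\qquad\qquad
\gamma_k~\eqdef~\inf_\tau\frac{1+\E[\min\{N_\tau,k-1\}]}{1+\E[Q(\tau)]},
\end{equation}
where $\tau\in[0,\infty]$ ranges over the stopping times of $N$.

\begin{theorem}[Myerson Auction vs.\ Online Posted Pricing]\label{thm:rev}
For every $k\ge1$ we have $\Re_{\opt/\opp}(k)=1/\gamma_k$, both for general and for regular distributions. For every $k\ge2$, this gap is strictly smaller than $\Re_{\ear/\opp}(k)$.
\end{theorem}

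\begin{theorem}[Prophet vs.\ Gambler]\label{thm:prophet}
For every $k\ge1$ and every finite sequence of independent nonnegative integrable values, a gambler with $k$ choices can obtain $\gamma_k$ times the expected sum of the $k$ largest values. No larger constant is possible.
\end{theorem}

The infimum in \eqref{eq:gamma} reduces to a minimum over $k-1$ thresholds. For example,
\[
\gamma_2~=~\min_{\theta\ge0}\frac{2-e^{-\theta}}{3-(2+\theta)e^{-2\theta}}.
\]
The table gives rounded numerical values, which are not used in the proofs.
\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
$k$ & $1$ & $2$ & $3$ & $4$\\ \hline\hline
$1-1/\sqrt{k+3}$ \cite{A14} & $1/2$ & $0.553$ & $0.592$ & $0.622$\\ \hline
tight against $\ear$ \cite{JMZ22} & $1/2$ & $0.615$ & $0.674$ & $0.712$\\ \hline
tight against $\opt$ (this work) & $1/2$ & $0.627$ & $0.685$ & $0.722$\\ \hline
\end{tabular}
\end{center}

The guarantee holds type by type. Given any $k$-unit auction, our mechanism serves each type of each buyer with exactly $\gamma_k$ times its probability in that auction. Hence it preserves a $\gamma_k$ fraction of the auction's revenue and welfare simultaneously. It does not need to know the arrival order in advance.

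\subsubsection{Upper Bound: Bernoulli Trials vs.\ Poisson Trials}

The mechanism serves a buyer in those states in which the fewest items have been sold. This is the principle of Alaei's magician \cite{A14}, also used in \cite{JMZ22}. We apply it to each type separately, with a target probability taken from the auction rather than from the relaxation.

Read backwards in time, the feasibility of this mechanism becomes a one-player game. The player runs Bernoulli trials and chooses their success probabilities adaptively. She pays for each success. She is rewarded for the expected number of successes, capped at $k$, in an \emph{independent repetition} of the trials she chose. Our main technical result is that infinitesimal trials are optimal in this game, so that the player only has to decide when to stop a Poisson process.

The proof has two steps. First, we bound the reward by functions that are additive over the trials, one for each tangent line of $Q$. Second, we show that no trial of positive size helps under these relaxed rewards. The first step rests on an inequality for Bernoulli sums. The idea of using their log-concavity to locate a worst case comes from the Bernoulli Sum Lemma of \cite{JJLZ21}, although we need a different inequality.

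\subsubsection{Lower Bound: From a Stopping Time to an Instance}

An optimal $\tau$ in \eqref{eq:gamma} describes the hard instance. First come $k$ buyers with the sure value $\Pr[\tau=\infty]$. Next comes a Poisson stream with values $\Pr[\tau>t]$, in decreasing order of $t$. Last comes a buyer with a huge and very unlikely value of mean $1$. The numerator in \eqref{eq:gamma} bounds the gambler's reward, and the denominator is the prophet's reward. This three-stage shape follows the hard instances of \cite{JMZ22}. For $k=2$ it recovers their bound of $0.6269$, which is therefore tight.

\subsection{Further related works}

\noindent{\bf Anonymous prices.}
The work \cite{JJLZ21} finds the exact $k$-unit gap between an anonymous reserve and an anonymous price. It also shows that anonymous mechanisms lose a factor $\Theta(\log k)$ for regular buyers. Jin and Li \cite{JL26} study anonymous pricing in large markets.

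\vspace{.1in}
\noindent{\bf Static thresholds.}
Chawla, Devanur and Lykouris \cite{CDL24} analyze $k$-unit gamblers who use one threshold. Jiang, Ma and Zhang \cite{JMZ23} prove that guarantee tight, using a general formulation of tight ratios as type-coverage programs. Our type-by-type guarantee takes the same viewpoint. Huang \cite{H26} studies static and supply-based prices for combinatorial buyers.

\vspace{.1in}
\noindent{\bf Choosing the order.}
In the {\sf Sequential Posted Pricing} mechanism of \cite{CHMS10,Y11,JJLZ21}, the seller also chooses the order. For one item, Peng and Tang \cite{PT26} obtain the ratio $0.745$, which nearly matches the i.i.d.\ bound. For recent work on i.i.d.\ values with several units, see \cite{CPV26,KM26}. Our results do not determine the tight ratios in these models.

\vspace{.1in}
\noindent{\bf Organization.}
Section~\ref{sec:prelim} collects notation and basic facts. Section~\ref{sec:main} proves both theorems from the result on adaptive trials, which is established in Section~\ref{sec:trials}. Two additional estimates for $k=3$ appear in Appendix~\ref{app:three}.

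\section{Notation and Preliminaries}\label{sec:prelim}

\noindent{\bf Notation.}
We write $[n]=\{1,\dots,n\}$ and $|z|_+=\max\{z,0\}$, and $\one\{\cdot\}$ is an indicator. Throughout, $k$ is fixed, $\gamma=\gamma_k$, and
\[
x_0~\eqdef~k-1-\gamma k .
\]
Clearly $\gamma\ge1/(k+1)$, and the choice $\tau=\infty$ gives $\gamma\le k/(k+1)$. In particular, $\gamma_1=1/2$.

\subsection{Probability}

The function $Q$ increases from $0$ to $k$. It is concave, with $Q'(t)=\Pr[N_t\le k-1]$. For a finite vector $\va=(a_i)$ of probabilities, let
\[
M(\va)~\eqdef~\E\Big[\min\Big\{k,\sum_iY_i\Big\}\Big],
\]
where the $Y_i$ are independent Bernoulli variables with means $a_i$. The next fact follows from Newton's inequalities (see also \cite[Section~3.1]{JJLZ21}).

\begin{fact}[Log-Concavity]\label{fact:lc}
The probabilities $p_\ell=\Pr[\sum_iY_i=\ell]$ are positive on an interval of integers and satisfy $p_\ell^2\ge p_{\ell-1}p_{\ell+1}$.
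\end{fact}

\noindent{\bf Optimal stopping.}
Let $h:[0,\infty)\to\mathbb R$ be bounded, nondecreasing, concave and Lipschitz. Define
\begin{align*}
u_h(x,t)&~\eqdef~\sup_\tau\E\big[(x-N_\tau+h(t+\tau))\cdot\one\{\tau<\infty\}\big],\\
\Delta_h(x,t)&~\eqdef~u_h(x,t)-u_h(x-1,t),\\
D_h&~\eqdef~\{(x,t):u_h(x,t)=x+h(t)\}.
\end{align*}
The function $u_h$ is Lipschitz, nondecreasing in both arguments, and at least $|x+h(t)|_+$.

\begin{fact}[Stopping a Poisson Process]\label{fact:stop}
The following hold.
\begin{enumerate}
\item Starting from $(x,t)$, it is optimal to stop at the first $s$ with $(x-N_s,t+s)\in D_h$.
\item The set $D_h$ is closed, and it is upward closed in both coordinates.
\item An optimal rule from $(x-1,t)$ stops in finite time with probability at most $\Delta_h(x,t)$.
\item If $h$ is differentiable and $(x,t)\in D_h$, then $h'(t)\le\Delta_h(x,t)$.
\end{enumerate}
\end{fact}

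\begin{proof}
The function $u_h$ is also the value of the stopping problem with reward $|x+h(t)|_+$. This reward is continuous, is bounded along the process, and vanishes after finitely many jumps. By the standard theory \cite[Section~2]{PS06}, it is optimal to stop when the value first equals the reward. At that moment, either the process is in $D_h$ or the reward is zero. Since $x+h(t)\ge0$ on $D_h$, Part~1 follows.

For Part~2, the nonnegative continuous function
\[
u_h(x,t)-x-h(t)=\sup_\tau\E\big[(h(t+\tau)-h(t)-N_\tau)\one\{\tau<\infty\}-(x+h(t))\one\{\tau=\infty\}\big]
\]
is nonincreasing in $x$ and in $t$. For Part~3, use the same rule from $(x,t)$, where it earns one more whenever it stops. For Part~4, waiting for time $s$ gives
\[
x+h(t)~=~u_h(x,t)~\ge~e^{-s}(x+h(t+s))+se^{-s}u_h(x-1,t).
\]
Equality holds at $s=0$, so the derivative of the right side at $s=0$ is nonpositive.
\end{proof}

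\subsection{Mechanisms}\label{sec:mech}

Buyer $j$ has value $b_j\sim F_j$, independently of the others. The arrival order is fixed before any value or random coin is drawn. An \emph{allocation rule} maps each value profile to a possibly random set of at most $k$ winners. Its \emph{interim allocation} is $y_j(b)=\Pr[j\text{ wins}\mid b_j=b]$. We use the easy direction of Border's theorem \cite{B91}.

\begin{fact}[Border's Inequality]\label{fact:border}
For any measurable sets $T_j$ of values, with $a_j=\Pr[b_j\in T_j]$,
\[
\sum_j\E[y_j(b_j)\cdot\one\{b_j\in T_j\}]~\le~M(\va).
\]
\end{fact}
Indeed, the number of winners with $b_j\in T_j$ is at most $k$, and at most the number of buyers with $b_j\in T_j$.

\vspace{.1in}
\noindent{\bf Online Posted Pricing.}
While items remain, the seller offers each arriving buyer a price in $[0,\infty]$, possibly at random. She may specify whether a buyer whose value equals the price is served.\footnote{To do without this convention, slightly raise each price at which a tie should be rejected. The loss can be made arbitrarily small.}

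\vspace{.1in}
\noindent{\bf Myerson Auction.}
We assume that the optimal revenue is finite. If it is not attained, our arguments apply to auctions that approach it. The \emph{virtual value} of a buyer is the slope of his revenue-quantile curve at his quantile. A distribution is \emph{regular} if this curve is concave.

\begin{fact}[Revenue Formulas \cite{M81}]\label{fact:myerson}
In a truthful mechanism that charges nothing at value zero, each $y_j$ is nondecreasing, and type $b$ of buyer $j$ pays $b\,y_j(b)-\int_0^by_j(s)\,\mathrm ds$ in expectation. The expected revenue equals the expected total virtual value of the winners.
\end{fact}

The \emph{triangle distribution} $\tri(v,q)$ of \cite{AHNPY19} has the revenue-quantile curve that joins $(0,0)$, $(q,vq)$ and $(1,0)$. For $q=1$ it is the point mass at $v$. It is regular, and its virtual value is $v$ with probability $q$ and negative otherwise.

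\section{Myerson Auction vs.\ Online Posted Pricing}\label{sec:main}

In this section we prove the following theorem and deduce Theorems~\ref{thm:rev} and~\ref{thm:prophet} from it.

\begin{theorem}[$\opt$ vs.\ $\opp$]\label{thm:main}
For every $k\ge1$, the following hold.
\begin{enumerate}
\item There are thresholds $0\le\theta_0\le\dots\le\theta_{k-2}\le\infty$ such that the infimum in \eqref{eq:gamma} is attained by $\tau=\min\{\theta_\ell:N_{\theta_\ell}\le\ell\}$, where $\min\emptyset=\infty$.
\item For every allocation rule, with interim allocation $\{y_j\}$, some online rule serves at most $k$ buyers and has interim allocation $\{\gamma y_j\}$. If each $y_j$ is nondecreasing, this rule posts prices.
\item On suitable instances, the best gambler's share of the prophet's reward is arbitrarily close to $\gamma$. The same holds for $\opp/\opt$ on triangle instances.
\item If $k\ge2$, then $\opp/\ear<\gamma$ on some triangle instance.
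\end{enumerate}
\end{theorem}

Part~2 relies on the next result, which we prove in Section~\ref{sec:trials}.

\begin{theorem}[Adaptive Trials Lemma]\label{thm:trials}
Consider finitely many Bernoulli trials, where the success probability of each trial is a function of the earlier outcomes. Let $\va$ be the random vector of the probabilities used, and let $K$ be the number of successes. Then
\[
\E\big[\,|x_0-K+\gamma M(\va)|_+\big]~\le~u_{\gamma Q}(x_0,0).
\]
\end{theorem}

\subsection{Optimal stopping rule}

\begin{claim}[Part~1 of Theorem~\ref{thm:main}]\label{cla:value}
We have $u_{\gamma Q}(x_0,0)=k-(k+1)\gamma$, and a threshold rule attains the infimum in \eqref{eq:gamma}.
\end{claim}

\begin{proof}
For every stopping time $\tau$,
\[
1+\E[\min\{N_\tau,k-1\}]-\gamma(1+\E[Q(\tau)])
=k-(k+1)\gamma-\E\big[\,|k-1-N_\tau|_+-\gamma(k-Q(\tau))\big].
\]
The left side has infimum zero, because the denominators in \eqref{eq:gamma} lie in $[1,k+1]$. Consider the expression in the last expectation. It vanishes if $\tau=\infty$, and it equals $x_0-N_\tau+\gamma Q(\tau)$ if $N_\tau\le k-1$. If $\tau<\infty$ and $N_\tau\ge k-1$, both expressions are negative, so it is better not to stop. Hence the supremum of that expectation is $u_{\gamma Q}(x_0,0)$, which proves the formula.

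By Fact~\ref{fact:stop}, the supremum is attained by stopping at the first $t$ with $t\ge\theta_{N_t}$, where $\theta_\ell=\inf\{t:(x_0-\ell,t)\in D_{\gamma Q}\}$. These thresholds are nondecreasing in $\ell$, and they are infinite for $\ell\ge k-1$. This is the stated rule.
\end{proof}

\begin{claim}[Crude Bounds]\label{cla:crude}
We have $\gamma_2<2/3$, $\gamma_3<0.69$, and $\gamma_k<1-1/k$ for all $k\ge4$.
\end{claim}

\begin{proof}
Stop at time $1$ if $N_1=0$, and otherwise never. This gives
\[
\gamma_k~\le~\frac{k-(k-1)/e}{k+1-(k-Q(1))/e}.
\]
For $k=2$, the right side is $(2-e^{-1})/(3-3e^{-2})<2/3$. In general, it is below $1-1/k$ exactly when $(k-1)Q(1)>e$. This holds for $k\ge4$, because $Q(1)\ge3-5.5/e>0.97$. For $k=3$, the thresholds $\theta_0=1$ and $\theta_1=2$ give
\[
\gamma_3~\le~\frac{3-2e^{-1}-e^{-2}}{4-5.5e^{-2}-9e^{-4}}~<~\frac{2.129}{3.090}~<~0.69.\qedhere
\]
\end{proof}

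\subsection{Upper bound}

Number the buyers in order of arrival. Let $Z_j$ be the number served among the first $j$. We define the rule as if the supply were unlimited.

\begin{mdframed}
When buyer $j$ arrives and $Z_{j-1}=\ell$:
\begin{enumerate}
\item Draw $\xi_j$ uniformly between $\Pr[Z_{j-1}<\ell]$ and $\Pr[Z_{j-1}\le\ell]$.
\item Serve the buyer if and only if $\gamma y_j(b_j)>\xi_j$.
\end{enumerate}
\end{mdframed}

The law of $Z_{j-1}$ can be computed from the distributions and interim allocations of the buyers who have already arrived. The variable $\xi_j$ is uniform on $[0,1]$ and independent of $b_j$, so the interim allocation is $\gamma y_j$. If $y_j$ is nondecreasing, Step~2 posts the price $\inf\{b:\gamma y_j(b)>\xi_j\}$. It remains to check the supply constraint.

\begin{claim}[Part~2 of Theorem~\ref{thm:main}]\label{cla:upper}
For every $s$ we have $\Pr[Z_s\le k-1]\ge\gamma$. Consequently, at most $k$ buyers are served.
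\end{claim}

\begin{proof}
For an integer $\ell$, let $U_j(\ell)=\E[\,|\ell-Z_j|_+]$. Then $U_j(\ell)-U_j(\ell-1)=\Pr[Z_j\le\ell-1]$. By the definition of $\xi_j$,
\[
U_j(\ell)~=~U_{j-1}(\ell)-\E\big[\min\{\gamma y_j(b_j),\ \Pr[Z_{j-1}\le\ell-1]\}\big].
\]
Define
\[
T_{j,\ell}=\{b:\gamma y_j(b)>\Pr[Z_{j-1}\le\ell-1]\},\quad
a_{j,\ell}=\Pr[b_j\in T_{j,\ell}],\quad
w_{j,\ell}=\E[y_j(b_j)\one\{b_j\in T_{j,\ell}\}].
\]
Splitting the minimum according to whether $b_j\in T_{j,\ell}$ gives
\begin{equation}\label{eq:rec}
U_j(\ell)~=~(1-a_{j,\ell})U_{j-1}(\ell)+a_{j,\ell}U_{j-1}(\ell-1)-\gamma\big(\E[y_j(b_j)]-w_{j,\ell}\big).
\end{equation}

We unroll \eqref{eq:rec} as a random walk. Start at $L_s=k-1$. For $j=s,s-1,\dots,1$, run a trial with success probability $a_{j,L_j}$. Set $L_{j-1}=L_j-1$ on success and $L_{j-1}=L_j$ on failure. Let $\va$ and $K$ be as in Theorem~\ref{thm:trials}, so that $L_0=k-1-K$. Put $z=\sum_{j\le s}\E[y_j(b_j)]$ and $w=\sum_{j\le s}w_{j,L_j}$.

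On every path of the walk we have $w\le z\le k$. Fact~\ref{fact:border}, applied to the sets selected by that path, also gives $w\le M(\va)$. Therefore
\begin{align*}
U_s(k-1)&~=~\E\big[\,|L_0|_+-\gamma(z-w)\big]\\
&~\le~\E\big[\,|L_0-\gamma(z-w)|_+\big]\\
&~\le~\gamma(k-z)+\E\big[\,|x_0-K+\gamma M(\va)|_+\big]\\
&~\le~k-\gamma z-\gamma,
\end{align*}
where the second step uses $w\le z$; the third uses $z\le k$ and $w\le M(\va)$; and the last uses Theorem~\ref{thm:trials} and Claim~\ref{cla:value}.

On the other hand, $U_s(k)\ge k-\E[Z_s]=k-\gamma z$. Subtracting gives $\Pr[Z_s\le k-1]\ge\gamma$. So whenever $Z_s\ge k$, we have $\xi_{s+1}\ge\gamma$, and the next buyer is not served.
\end{proof}

\subsection{Lower bound}

Let $\tau$ be the optimal threshold rule. It takes finitely many values, and $\Pr[\tau=\infty]>0$.

\begin{example}[Lower-Bound Instance]\label{ex:hard}
Fix small $\delta,\eps>0$. Let $q=1-e^{-\delta}$ and $\sigma=\lceil\tau/\delta\rceil$, and let $r\ge1$ be an integer that bounds all finite values of $\sigma$. The following independent values arrive in this order:
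\begin{itemize}
\item $k$ \emph{sure} values, each equal to $\Pr[\sigma=\infty]$;
\item $r$ \emph{rare} values with indices $i=r,r-1,\dots,1$, where value $i$ equals $\Pr[\sigma\ge i]$ with probability $q$ and is zero otherwise;
\item one \emph{final} value, which equals $1/\eps$ with probability $\eps$ and is zero otherwise.
\end{itemize}
In the corresponding triangle instance, a value that equals $v$ with probability $p$ is replaced by a buyer with distribution $\tri(v,p)$.
\end{example}

\begin{claim}[Parts~3 and~4 of Theorem~\ref{thm:main}]\label{cla:lower}
As $\delta,\eps\to0$ in Example~\ref{ex:hard}:
\begin{enumerate}
\item Every gambler, and $\opp$, earns at most $1+\E[\min\{N_\tau,k-1\}]+o(1)$.
\item The prophet, and $\opt$, earns at least $1+\E[Q(\tau)]-o(1)$.
\item $\ear\ge1+\E[\min\{\tau,k\}]-o(1)$, and $\E[\min\{\tau,k\}]>\E[Q(\tau)]$ if $k\ge2$.
\end{enumerate}
\end{claim}

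\begin{proof}
The values in the example are the positive parts of the virtual values of the triangle instance. By Fact~\ref{fact:myerson}, $\opt$ equals the prophet's reward, and $\opp$ is at most the best gambler's reward.

Fix a gambler. We may assume that she never takes a zero. Let $C_i$ be the number of values she takes before rare value $i$, and $C_0$ the number she takes before the final value. Write $z_i=\E[C_i]$ and $V_i(\ell)=\E[\,|\ell-C_i|_+]$. Rare value $i$ is independent of $C_i$, so
\[
V_{i-1}(\ell)~\ge~V_i(\ell)-q\Pr[C_i\le\ell-1]~=~(1-q)V_i(\ell)+qV_i(\ell-1).
\]
Let $K_i$ count the intervals among $(0,\delta],\dots,((i-1)\delta,i\delta]$ that contain a jump of $N$. The last inequality says that $V_i(k-1-K_i)$, for $i=0,\dots,r$, is a nonnegative supermartingale in the filtration of $N$ at the times $i\delta$. Moreover, $\sigma$ is a stopping time of this filtration. Set $K_\infty=\infty$ and $z_\infty=0$. Optional stopping and the bound $V_i(\ell)\ge|\ell|_+-z_i$ give
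\[
V_0(k-1)~\ge~\E[\,|k-1-K_\sigma|_+]-\E[z_\sigma].
\]
Before the final value, the gambler earns
\[
z_r\Pr[\sigma=\infty]+\sum_{i\in[r]}(z_{i-1}-z_i)\Pr[\sigma\ge i]~=~z_0-\E[z_\sigma].
\]
From the final value she earns at most $\Pr[C_0\le k-1]=k-z_0-V_0(k-1)$. Her total is thus at most
\[
k-\E[\,|k-1-K_\sigma|_+]~=~1+\E[\min\{K_\sigma,k-1\}].
\]
Since $K_\sigma\to N_\tau$ almost surely, Part~1 follows.

The prophet can take the final value whenever it is nonzero. Otherwise he takes nonzero rare values in increasing order of index, and fills any remaining places with sure values. Let $K'_i$ count the nonzero rare values with index at most $i$, and set $K'_\infty=\infty$. His reward is $1+(1-\eps)\E[\min\{K'_\sigma,k\}]$, where $K'$ is independent of $\sigma$. Given $\tau<\infty$, the binomial variable $K'_\sigma$ converges in law to a Poisson variable of mean $\tau$. This proves Part~2.

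The relaxation can spend mass $\eps$ on the final value. It can then use $1-\eps$ times the fractional solution that fills mass $k$ in the prophet's order. This earns $1+(1-\eps)\E[\min\{q\sigma,k\}]$, and $q\sigma\to\tau$. For $k\ge2$, Claim~\ref{cla:crude} gives $\gamma<k/(k+1)$, which rules out both $\theta_0=0$ and $\theta_0=\infty$. So $0<\tau<\infty$ with positive probability, and on this event $Q(\tau)<\min\{\tau,k\}$. This proves Part~3.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:rev} and~\ref{thm:prophet}]
Apply Part~2 of Theorem~\ref{thm:main} to Myerson's auction. By Fact~\ref{fact:myerson}, the resulting prices earn $\gamma\cdot\opt$. Applied to the prophet's allocation rule, it gives a gambler who earns $\gamma\sum_j\E[b_jy_j(b_j)]$, which is $\gamma$ times the prophet's reward. Parts~3 and~4 give the remaining statements.
\end{proof}

\section{Bernoulli Trials vs.\ Poisson Trials}\label{sec:trials}

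We now prove Theorem~\ref{thm:trials}. Two small cases can be settled directly.

\vspace{.1in}
\noindent{\bf The cases $k\in\{1,2\}$.}
Since $M\le k$, the payoff $|x_0-K+\gamma M(\va)|_+$ vanishes whenever $K\ge k-1$. This settles $k=1$. For $k=2$, only the path on which all trials fail matters. Let $\va$ be the vector used on that path, and write its probability as $\prod_i(1-a_i)=e^{-\theta}$; we may assume $\theta<\infty$. A Bernoulli variable of mean $a$ is stochastically dominated by a Poisson variable of mean $-\ln(1-a)$, so $M(\va)\le Q(\theta)$. The expected payoff is therefore at most $e^{-\theta}|x_0+\gamma Q(\theta)|_+\le u_{\gamma Q}(x_0,0)$.

\vspace{.1in}
From now on $k\ge3$. We first prove an inequality for Bernoulli sums. We then use it to bound $M$ by additive functions, and finally remove the trials one at a time.

\subsection{An inequality for Bernoulli sums}

\begin{lemma}[Adjacent Tails]\label{lem:tails}
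Let $0<a<1$ and $o=a/(1-a)$. Let $Y$ be the sum of independent Bernoulli variables with means at most $a$ and an independent Poisson variable, possibly of mean zero. For an integer $m\ge1$, write
\[
p_\ell=\Pr[Y=\ell],\quad A=\Pr[Y\le m-1],\quad B=\Pr[Y\le m],\quad S=(1-a)B+aA,
\]
and let $U=\E[\,|m-Y|_+]$. Then the following hold.
\begin{enumerate}
\item The ratios $R_\ell=\ell p_\ell/p_{\ell-1}$ satisfy $0\le R_\ell-R_{\ell+1}\le o$ whenever $\ell\ge1$ and $p_\ell>0$.
\item $\displaystyle\frac{BS}{A}~\le~B+(1-a)\frac{m+1}{m}p_{m+1}+\frac{p_mU}{mA}~\le~1+\frac1m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $p_0>0$. A Poisson variable is a limit of Bernoulli sums with small means, so we may assume $Y=\sum_{i\in[n]}Y_i$. Let $o_i\le o$ be the odds of $Y_i=1$, and let $\phi_i(\ell)=\Pr[Y_i=0\mid Y=\ell]$. Then
\[
(\ell+1)p_{\ell+1}=\sum_i\Pr[Y_i=1,\,Y=\ell+1]=\sum_io_i\Pr[Y_i=0,\,Y=\ell],
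\]
so $R_{\ell+1}=\sum_io_i\phi_i(\ell)$. Given $Y=\ell$, the odds of $Y_i=1$ are
\[
o_i\cdot\Pr[Y-Y_i=\ell-1]\,/\,\Pr[Y-Y_i=\ell].
\]
By Fact~\ref{fact:lc}, these odds are nondecreasing in $\ell$. Thus the differences $\phi_i(\ell-1)-\phi_i(\ell)$ are nonnegative. They sum to $1$, because $\sum_i\phi_i(\ell)=n-\ell$. This proves Part~1.

Part~2 is immediate if $p_m=0$, since then $A=B=S=1$. Otherwise, Part~1 gives
\[
\ell p_\ell~\le~\big(R_{m+1}+(m+1-\ell)\,o\big)\,p_{\ell-1},\qquad\forall\ell\in[m].
\]
Summing over $\ell$ yields $mB-U\le R_{m+1}A+oU$. Equivalently,
\[
(1-a)mB~\le~(1-a)R_{m+1}A+U.
\]
Multiply by $p_m/(mA)$ and add $B$. Since $S=A+(1-a)p_m$, this is the first inequality.

By log-concavity, $p_{\ell-i}\,p_m\le p_\ell\,p_{m-i}$ for all $\ell\in[m]$ and $i\ge1$. Summing over both indices gives $p_mU\le AB$. The middle expression is therefore at most $(1+1/m)(B+p_{m+1})\le1+1/m$.
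\end{proof}

\subsection{Relaxing the reward}

For $\pi\in(0,1]$ and $a\in[0,1]$, define
\[
Q^*(\pi)~\eqdef~\sup_{t\ge0}\{Q(t)-\pi t\},\qquad
g(\pi,a)~\eqdef~\frac{\pi}{1-a+a\gamma\pi},\qquad
c_\pi(a)~\eqdef~\int_0^ag(\pi,s)\,\mathrm ds .
\]
For $\pi=0$, put $Q^*(0)=k$ and $g(0,\cdot)=c_0=0$. Thus $t\mapsto Q^*(\pi)+\pi t$ is the tangent of $Q$ with slope $\pi$, or its asymptote if $\pi=0$. We have $0\le g\le1/\gamma$. For $a<1$, the function $g(\cdot,a)$ is increasing and concave.

The set of \emph{admissible slopes} is $\Pi=[0,1]$ if $k\ge4$, and $\Pi=\{0\}\cup[1/2,1]$ if $k=3$.

\begin{lemma}[Additive Bound]\label{lem:additive}
For every $\pi\in\Pi$ and every vector $\va$,
\[
M(\va)~\le~Q^*(\pi)+\sum_ic_\pi(a_i).
\]
\end{lemma}

\begin{proof}
The case $\pi=0$ is trivial. For $\pi>0$, fix the length $n$ of $\va$ and maximize
\[
\E\Big[\min\Big\{k,\ N_t+\sum_iY_i\Big\}\Big]-\pi t-\sum_ic_\pi(a_i)
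\]
over $\va\in[0,1]^n$ and $t\ge0$, where $N_t$ is independent of the $Y_i$. The maximum exists because the first term is bounded. It suffices to show that a maximizer has $\va=\mathbf 0$, since the maximum is then $Q^*(\pi)$.

Suppose instead that the largest coordinate $a=a_i$ is positive. Let $Y=N_t+\sum_{i'\ne i}Y_{i'}$, and use the notation of Lemma~\ref{lem:tails} with $m=k-1$. The partial derivatives of the expectation in $a_i$ and in $t$ are $B$ and $S$, respectively. Decreasing $a_i$ and increasing $t$ are both feasible, so
\begin{equation}\label{eq:foc}
B~\ge~g(\pi,a)\qquad\text{and}\qquad S~\le~\pi .
\end{equation}
Since $g(\pi,1)=1/\gamma>1$, we have $a<1$. Hence Lemma~\ref{lem:tails} applies.

By \eqref{eq:foc} and the monotonicity of $g$, we have $B(1-a+a\gamma S)\ge S=(1-a)B+aA$. This simplifies to
\begin{equation}\label{eq:contra}
\gamma BS~\ge~A.
\end{equation}
Lemma~\ref{lem:tails} now forces $\gamma\ge1-1/k$. For $k\ge4$, this contradicts Claim~\ref{cla:crude}. For $k=3$, the contradiction is given by Claim~\ref{cla:three-a}.
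\end{proof}

We combine these bounds into one smooth function. Fix $\eps>0$ and a finite set $P\subseteq\Pi$ that contains $0$. Define
\[
H(\va,t)~\eqdef~-\eps\ln\bigg(\frac1{|P|}\sum_{\pi\in P}\exp\Big(-\frac{Q^*(\pi)+\pi t+\sum_ic_\pi(a_i)}{\eps}\Big)\bigg).
\]
This soft minimum exceeds the minimum of the $|P|$ numerators by an amount in $[0,\eps\ln|P|]$. It is therefore bounded, and Lemma~\ref{lem:additive} gives $H(\va,0)\ge M(\va)$. It is also smooth, and it is nondecreasing and concave in $t$.

The derivatives $\partial_tH$ and $\partial_{a_i}H$ are averages of $\pi$ and of $g(\pi,a_i)$ over $P$, with the same weights. By Jensen's inequality,
\begin{equation}\label{eq:hj}
\partial_{a_i}H~\le~g(\partial_tH,\,a_i)\qquad\text{whenever }a_i<1.
\end{equation}

\subsection{Removing the trials}

Define $W(x,\va)\eqdef u_h(x,0)$ for $h=\gamma H(\va,\cdot)$. This is the value of continuing with Poisson trials after the trials $\va$, under the relaxed reward. We write $(\va,a)$ for the vector $\va$ extended by one coordinate.

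\begin{lemma}[One Trial Does Not Help]\label{lem:step}
For all $x\in\mathbb R$, all vectors $\va$ and all $a\in[0,1]$,
\[
(1-a)\,W(x,(\va,a))+a\,W(x-1,(\va,a))~\le~W(x,\va).
\]
\end{lemma}

\begin{proof}
Let $f(a)$ be the left side. Then $f$ is Lipschitz and $f(0)=W(x,\va)$. It suffices to show $f'(a)\le0$ at every $a\in(0,1)$ where $f$ is differentiable.

Fix such an $a$. Write $h(t)=\gamma H((\va,a),t)$ and $d(t)=\gamma\,\partial_aH((\va,a),t)$. Let $\tau$ and $\tau'$ be the optimal rules of Fact~\ref{fact:stop} from $(x,0)$ and from $(x-1,0)$, driven by the same Poisson process. Since $D_h$ is upward closed, $\tau\le\tau'$. On the event $\tau<\infty$, put $\Delta=\Delta_h(x-N_\tau,\tau)$. Neither rule stops before $\tau$, so the strong Markov property gives
\[
\Delta_h(x,0)~=~\E[\Delta\cdot\one\{\tau<\infty\}].
\]
Keeping $\tau$ and $\tau'$ fixed while $a$ varies gives a differentiable lower bound on $f$ that is tight at the chosen $a$. The two derivatives must agree there, so
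\begin{equation}\label{eq:deriv}
f'(a)~=~\E\Big[\big((1-a)\,d(\tau)-\Delta\big)\one\{\tau<\infty\}+a\,d(\tau')\one\{\tau'<\infty\}\Big].
\end{equation}

Condition on the path up to time $\tau<\infty$. By concavity and Part~4 of Fact~\ref{fact:stop}, we have $h'(t)\le h'(\tau)\le\Delta$ for all $t\ge\tau$. Together with \eqref{eq:hj}, this gives
\[
d(t)~\le~\frac{h'(t)}{1-a+a\,h'(t)}~\le~\frac{\Delta}{1-a+a\Delta},\qquad\forall t\ge\tau .
\]
By Part~3 of Fact~\ref{fact:stop}, the conditional probability of $\tau'<\infty$ is at most $\Delta$. Hence the conditional expectation of the integrand in \eqref{eq:deriv} is at most
\[
(1-a+a\Delta)\cdot\frac{\Delta}{1-a+a\Delta}-\Delta~=~0.
\]
On the event $\tau=\infty$, the integrand vanishes. Thus $f'(a)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trials} for $k\ge3$]
We have $|x+\gamma M(\va)|_+\le|x+\gamma H(\va,0)|_+\le W(x,\va)$. Applying Lemma~\ref{lem:step} to the trials from last to first gives
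\[
\E\big[\,|x_0-K+\gamma M(\va)|_+\big]~\le~\E[W(x_0-K,\va)]~\le~W(x_0,\emptyset).
\]
Let $\overline Q(t)=\inf_{\pi\in\Pi}\{Q^*(\pi)+\pi t\}$. Finitely many admissible lines approximate $\overline Q$ uniformly on $[0,\infty)$: take tangents along a fine grid of a bounded interval, together with the line of slope $0$. We can therefore choose $P$, and then $\eps$, so that $H(\emptyset,\cdot)$ is uniformly as close to $\overline Q$ as we wish. It follows that the expected payoff is at most $u_{\gamma\overline Q}(x_0,0)$.

For $k\ge4$ we have $\overline Q=Q$ by concavity. For $k=3$, Claim~\ref{cla:three-b} shows that replacing $Q$ by $\overline Q$ does not change the value. This completes the proof.
\end{proof}

\appendix
\section{The Case of Three Units}\label{app:three}

Throughout this appendix $k=3$, so $\gamma<0.69$ by Claim~\ref{cla:crude}.

\begin{claim}[Lemma~\ref{lem:additive} for $k=3$]\label{cla:three-a}
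If $\pi\ge1/2$, then \eqref{eq:foc} and \eqref{eq:contra} cannot both hold.
\end{claim}

\begin{proof}
Suppose that they do, and use the notation of Lemma~\ref{lem:tails} with $m=2$. From $g(\pi,a)\le B\le1$ we obtain
\[
o~\le~\frac{1-\pi}{\pi(1-\gamma)}~<~3.3 .
\]
Part~1 of that lemma gives $p_0p_2\le p_1^2/2\le A^2/2$. Since $U=A+p_0$, we get $p_2U/A\le p_2+A/2$. Then \eqref{eq:contra} and Part~2 give
\[
\frac1\gamma~\le~B+\frac32(1-a)p_3+\frac{p_2}2+\frac A4
~=~\frac32\Big(1-\frac A6-ap_3-\Pr[Y\ge4]\Big).
\]
Hence $A/6+ap_3+\Pr[Y\ge4]<0.034$. In particular, $A+\Pr[Y\ge4]<0.204$.

If $p_3>0$, then $R_3\le R_4+o$ and $o=(1+o)a$ give
\[
3p_3^2~\le~p_2(4p_4+op_3)~\le~4.3\,(p_4+ap_3)~<~0.1462 .
\]
So $p_3<0.221$ in every case, and $p_2>1-0.204-0.221=0.575$. Finally, $R_2\le R_3+o$ gives
\[
1.15~<~2p_2~\le~p_1\Big(\frac{3p_3}{p_2}+o\Big)~<~0.204\cdot(1.16+3.3)~<~0.91,
\]
a contradiction.
\end{proof}

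\begin{claim}[Small Slopes Are Not Needed]\label{cla:three-b}
We have $u_{\gamma\overline Q}(x_0,0)=u_{\gamma Q}(x_0,0)$.
\end{claim}

\begin{proof}
Let $t_0$ solve $Q'(t_0)=1/2$. Then $\overline Q=Q$ on $[0,t_0]$, and $\overline Q(t)=\min\{3,\,Q(t_0)+(t-t_0)/2\}$ for $t\ge t_0$. Since $Q'(2.5)=6.625\,e^{-2.5}>1/2$, we have $t_0>2.5$. Therefore
\[
3-Q(t_0)~=~Q'(t_0)+(2+t_0)e^{-t_0}~<~0.5+4.5\,e^{-2.5}~<~0.87 .
\]
Let $\rho_\ell(t)=|\ell-3\gamma+\gamma\overline Q(t)|_+$, so that the positive part of the reward at time $t$ is $\rho_{2-N_t}(t)$. For $t\ge t_0$ we have
\[
\rho_\ell=0\ \ (\ell\le0),\qquad \rho_1>1-0.69\cdot0.87>\gamma/2,\qquad \rho_2=\rho_1+1 .
\]
Each $\rho_\ell$ grows at rate at most $\gamma/2$ on this range. Thus $\rho_\ell'\le\rho_\ell-\rho_{\ell-1}$ almost everywhere, for all $\ell\le2$, and $\rho_{2-N_t}(t)$ is a nonnegative supermartingale for $t\ge t_0$.

The expected reward of any rule $\tau$ is therefore at most the expectation of this process at time $\min\{\tau,t_0\}$. Since $\overline Q=Q$ on $[0,t_0]$, that expectation is at most $u_{\gamma Q}(x_0,0)$. The reverse inequality follows from $\overline Q\ge Q$.
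\end{proof}

\end{document}
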